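\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Fb}{\mathbb{F}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\cf}{\mathfrak{c}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\Df}{\mathfrak{D}}
\newcommand{\ef}{\mathfrak{e}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
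\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ebf}{\mathbf{e}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Theta series and weight one cusp forms]{Theta Series and the Dimension of Spaces of Weight One Cusp Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the dimension of the space of weight one cusp forms on $\Gamma(N)$, valid for almost all $N$ and for all $N$ divisible by $3$ or $4$. For these levels, Hecke's theta series span all but a vanishing proportion of the space. We also obtain a dimension formula with a power saving error term over every totally real field.
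\end{abstract}
\maketitle

\section{Introduction}

For a positive integer $N$, let $S_1(N)$ be the space of holomorphic cusp forms of weight one on the principal congruence subgroup $\Gamma(N) \subset \SL_2(\Zb)$. Hecke \cite{Hecke} attached theta series of weight one to lattices in quadratic fields, real as well as imaginary. We write $\Theta(N) \subset S_1(N)$ for the subspace of forms that are linear combinations of such series. In the real quadratic case, Li \cite{Li} evaluated the Petersson norm of the vector-valued series in terms of Rademacher symbols, which in particular decides when it vanishes. Two older questions lie behind this. How many independent theta series are there, and how much of $S_1(N)$ do they fill? Neither the Riemann--Roch theorem nor the trace formula computes $\dim S_1(N)$. Here we answer both questions asymptotically for almost all $N$.

For a fundamental discriminant $D$, let $\chi_D$ be its character, $h(D)$ the narrow class number and $w(D)$ the number of roots of unity of $\Qb(\sqrt D)$. Put
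\begin{equation}
\label{eq:A}
A(N) := \sum_{D < 0,\ D \mid N} \frac{h(D)}{2 w(D) |D|} \prod_{p \mid N} \left(1 - \frac{\chi_D(p)}{p^2}\right),
\end{equation}
and let $\rad(N)$ be the product of the primes dividing $N$.

\begin{thm}
\label{thm:main}
For all $N$ and $\eps > 0$, we have
\begin{equation}
\label{eq:main1}
\dim S_1(N) = \dim \Theta(N) + O_\eps\big(N^{1+\eps} \rad(N)^{6/7}\big).
\end{equation}
If $N \ge 16$ is divisible by a negative fundamental discriminant $-\Delta$, then $\dim S_1(N)$ and $\dim \Theta(N)$ are both equal to
\begin{equation}
\label{eq:main2}
A(N) N^2 \left(1 + O\left(\frac{\Delta^{3/2} (\log\log N)^2}{\log N}\right)\right)
\end{equation}
with an absolute implied constant. In particular,
$$\dim S_1(N) \sim \dim \Theta(N) \sim A(N) N^2$$
as $N \to \infty$ in a set of density one that contains every multiple of $3$ and every multiple of $4$.
\end{thm}

\begin{rmk}
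By Siegel's theorem and Eq.\ \eqref{eq:CM} below, we have $\dim S_1(N) \sim \dim \Theta(N)$ in the wider range $\Delta \le N^{2/7 - \eps}$. We do not obtain an asymptotic formula when $N$ is prime, or when $N$ is divisible by no negative discriminant. The expected formula for prime level \cite[\S 1]{Duke} remains open.
\end{rmk}

As an example, let $q > 3$ be a prime with $q \equiv 3 \bmod 4$. The proof of Prop.\ \ref{prop:theta} then gives $\dim \Theta(q^k)$ exactly, and
$$
\dim S_1(q^k) = \frac{h(-q)(q^{2k-1} + 1) - q^{k-1}(q+1)}{4} + O_\eps\big(q^{k + 6/7 + k\eps}\big).
$$
This is an asymptotic formula uniformly in $q$ and $k \ge 2$. For $q = 23$ and $k = 1$ the main term is $12$, which counts the translates of $\eta(\tau)\eta(23\tau)$.

The forms orthogonal to the theta series come from Galois representations with projective image $A_4$, $S_4$ or $A_5$, which are called \emph{exotic}. Eq.\ \eqref{eq:main1} rests on the following bound for their number. We prove it over any totally real field $F$, and write $|\af|$ for the absolute norm of an ideal $\af$.

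\begin{thm}
\label{thm:exotic}
Let $\nf \subset \Oc_F$ be a nonzero ideal. Up to conjugacy, there are $O_{F,\eps}(|\rad \nf|^{6/7 + \eps})$ totally odd representations $\mathrm{Gal}(\overline F/F) \to \PGL_2(\Cb)$ that have image $A_4$, $S_4$ or $A_5$ and are unramified at all primes not dividing $\nf$.
\end{thm}

For instance, there are $O_\eps(D^{3/7+\eps})$ quintic $A_5$-fields of discriminant $D$ that are not totally real, since such a $D$ is a square.

Let $S_1(\nf)$ be the space of Hilbert cusp forms of parallel weight one on $\Gamma(\nf) \subset \SL_2(\Oc_F)$, and $\Theta(\nf)$ its subspace of theta series. For a quadratic extension $K/F$ whose discriminant $\Df_K$ divides $\nf$, we define in Eq.\ \eqref{eq:MK} an explicit number $M_K(\nf)$ in terms of a class number and the units of $K$.

\begin{thm}
\label{thm:Hilbert}
For every totally real field $F$, we have
\begin{equation}
\label{eq:Hilbert}
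\dim S_1(\nf) = \sum_{K:\ \Df_K \mid \nf} M_K(\nf) + O_{F, \eps}\big(|\nf|^{1+\eps} |\rad \nf|^{6/7}\big) \ll_{F,\eps} |\nf|^{2+\eps}.
\end{equation}
Fix a CM extension $K/F$ with $\Df_K \neq (1)$. For all $\nf$ of large norm divisible by $\Df_K$, we have $\dim \Theta(\nf) \gg_K |\nf|^2$ and
$$\dim \Theta(\nf)/\dim S_1(\nf) = 1 - O_{K,\eps}(|\nf|^{-1/7+\eps}).$$
\end{thm}

Since $\Gamma(\nf)$ has covolume $\asymp |\nf|^3$, the exact growth exponent of $\dim S_1(\nf)$ in terms of the covolume is $2/3$.

The first power saving for the number of exotic forms is due to Duke \cite{Duke}, who bounded the number of those of prime level $q$ by $O(q^{11/12}\log^4 q)$. Wong \cite{Wong} treated general levels, and Michel and Venkatesh \cite{MV} obtained $O(q^{6/7+\eps})$ for any level $q$ and fixed character. For octahedral forms, see also \cite{Ellenberg, Kluners, BG}. Recently, Alberts \cite{Alberts} used Serre's modularity conjecture to count odd projective representations over finite fields with prescribed tame inertia.

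The exponent $6/7$ in Theorem \ref{thm:exotic} is that of \cite{MV}. What is new is that the conductor is replaced by the product of the ramified primes. This is essential for Theorem \ref{thm:main}. An exotic representation can be locally irreducible at each prime dividing a squarefree $N$. All its twists then have conductor at least $N^2$, and together they contribute about $N$ to $\dim S_1(N)$. A bound in terms of the conductor therefore leads to the error term $N^{19/7+\eps}$, which is larger than the main term.

To avoid this loss, we note that up to twist an exotic representation has only boundedly many possible local components at each prime. Once these are fixed at the ramified primes, we realize the exotic forms as vector-valued forms for a single representation of $\SL_2(\Oc_F)$, whose dimension is about $|\rad \nf|$. We then follow the strategy of \cite{Duke} and \cite{MV}. It combines an upper bound for the Petersson norm, Duke's linear relations among Hecke eigenvalues, and bounds for Kloosterman sums, which here are twisted by matrix coefficients. Spectral formulas with prescribed local components are developed in general in \cite{HPY}, but Bessel's inequality is enough for us. The local components of theta series are not restricted in this way, and that is why they dominate.

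We fix notation in \S \ref{sec:setup}. In \S \ref{sec:calculations} we count the theta series and prove a mean value estimate for exotic forms. The three theorems are deduced in \S \ref{sec:proof}.

\section{Setup.}
\label{sec:setup}

\subsection{Notation.}
Let $F$ be totally real of degree $g$, with ring of integers $\Oc$, different $\df$ and adeles $\Ab = F_\infty \times \Ab_f$. Implied constants may depend on $F$ and $\eps$, and $\eps$ may change from line to line. We use freely that $C^{\omega(\af)} \ll_C |\af|^\eps$, where $\omega(\af)$ is the number of prime factors of $\af$, as well as the divisor bound.

We extend the norm $\Nm$ and the trace of $F/\Qb$ to $F \otimes \Cb$, and put $\ebf(x) := e^{2\pi i \tr x}$. Let $\psi = \prod \psi_v$ be the character of $\Ab/F$ that equals $\ebf$ on $F_\infty$. We write $\tau = u + iv \in \Hc^g$ and
$$\mathbf n(b) := \smat{1}{b}{0}{1}, \qquad \bar{\mathbf n}(b) := \smat{1}{0}{b}{1}.$$
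Let $U(\pf^k) \subset \SL_2(\Oc_\pf)$ and $U(\nf) \subset \SL_2(\widehat\Oc)$ be the principal congruence subgroups.

\subsection{Weight One Forms.}
\label{subsec:weight1}
A cuspidal representation $\pi = \pi_\infty \otimes \pi_f$ of $\GL_2(\Ab)$ has \emph{weight one} if each archimedean component is the principal series attached to the characters $1$ and $\mathrm{sgn}$. Such a $\pi$ corresponds to an irreducible, totally odd Artin representation $\rho_\pi$ \cite{DS, RT, Wiles}, compatibly with the local Langlands correspondence at every prime (see \cite[\S 12]{JL}).

Let $[\pi]$ be the class of $\pi$ under twisting by Hecke characters of finite order. Knowing $[\pi]$ is equivalent to knowing the projective representation $\tilde\rho_\pi$, whose image is either dihedral or exotic. We have $\pi \otimes \chi \cong \pi$ with $\chi \ne 1$ exactly when $\rho_\pi$ is induced from the quadratic extension cut out by $\chi$.

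Conversely, every irreducible, totally odd projective representation is some $\tilde\rho_\pi$, by Tate's lifting theorem \cite[\S 6]{Serre} and the modularity of totally odd Artin representations \cite{KW, PS}. In the exotic case, this converse serves only to state Theorem \ref{thm:exotic} in terms of Galois representations.

We always realize a representation $\pi_\pf$ in its Kirillov model. This is a space of functions $x$ on $F_\pf^\times$ that contains $C_c^\infty(F_\pf^\times)$, with
$$\smat{a}{b}{0}{1} x(y) = \psi_\pf(by)\, x(ay), \qquad \|x\|^2 = \int |x(y)|^2 d^\times y, \qquad \mathrm{vol}(\Oc_\pf^\times) = 1.$$
For a unitary character $\mu$, the map $x \mapsto \mu x$ is an $\SL_2(F_\pf)$-equivariant isometry from $\pi_\pf$ to $\pi_\pf \otimes \mu$.

For $x \in \pi_f$, let $\varphi_x \in \pi$ be the tensor product of $x$ with the holomorphic vector of weight one. Its restriction to $\SL_2(\Ab)$ corresponds to the cusp form
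\begin{equation}
\label{eq:fx}
f_x(\tau) = \sum_{n \in F,\ n \gg 0} \Nm(n)^{1/2} x(n) \ebf(n\tau),
\end{equation}
which satisfies $f_x|_1\gamma = f_{\gamma^{-1}x}$ for $\gamma \in \SL_2(F)$. We normalize all Petersson products with probability measures. Fourier inversion along the determinant gives
\begin{equation}
\label{eq:restriction}
\langle f_x, f_{x'} \rangle = \sum_\chi \langle \varphi_x, \varphi_{x'} \cdot (\chi\circ\det) \rangle \qquad (x \in \pi_f,\ x' \in \pi'_f),
\end{equation}
where $\chi$ runs over Hecke characters of finite order (compare \cite{LL}).

By Chevalley's theorem on congruence subgroups of $\Oc^\times$, each form in $S_1(\nf)$ is modular for a congruence subgroup of $\GL_2^+(\Oc)$. It therefore extends to $\GL_2(\Ab)$, and is a sum of forms $f_x$. Averaging over $U(\nf)$ and using Eq.\ \eqref{eq:restriction}, we obtain the orthogonal decomposition
\begin{equation}
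\label{eq:decomp}
S_1(\nf) = \bigoplus_{[\pi]} S(\pi, \nf), \qquad S(\pi, \nf) := \{f_x : x \in \pi_f^{U(\nf)}\}.
\end{equation}
The space $\Theta(\nf)$ is the sum of the terms with $\tilde\rho_\pi$ dihedral \cite{ST, LL}.

\subsection{Fixed Vectors.}
Each class $[\pi]$ makes only a small contribution to \eqref{eq:decomp}.

\begin{lemma}
\label{lemma:fixed}
Let $\pi_f$ be an irreducible admissible representation of $\GL_2(\Ab_f)$ with infinite-dimensional local components. Then $\dim \pi_f^{U(\nf)} \ll |\nf|^{1+\eps}$. This space is zero unless $\pi_\pf$ has an unramified twist for every $\pf \nmid \nf$.
\end{lemma}

\begin{proof}
The group $\GL_2(\Oc_\pf)$ acts on the $\SL_2(\Oc_\pf)$-fixed vectors through the determinant, and an eigenvector is a spherical vector in a twist of $\pi_\pf$. Two unramified twists differ by an unramified character. So this space has dimension $1$ if $\pi_\pf$ has an unramified twist, and dimension $0$ otherwise.

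Now let $x$ be fixed by $U(\pf^k)$ with $k \ge 1$, and put $\delta := \ord_\pf \df$. Invariance under $\mathbf n(\pf^k)$ shows that $x$ is supported on $\ord_\pf y \ge -k-\delta$. If $x$ also vanishes for $\ord_\pf y \le k - \delta$, it is fixed by $\mathbf n(\pf^{-k-1})$ and $\bar{\mathbf n}(\pf^k)$. These generate $\SL_2(F_\pf)$, so $x = 0$. Hence $x$ is determined by its values on $2k+1$ cosets of $\Oc_\pf^\times$.

Invariance under $\diag(a, a^{-1})$ shows that $x(y)$ determines $x(a^2y)$ for $a \in 1 + \pf^k$. So the dimension is at most $(2k+1)|\pf|^k$ for $\pf \nmid 2$, and at most $2^{g+1}$ times this for $\pf \mid 2$. The lemma follows by taking the product over $\pf$.
\end{proof}

\subsection{Petersson Norm.}
For Hecke's series, the Petersson norm is known exactly \cite{Li}. For exotic forms we need only the following upper bound, as in \cite{Duke}.

\begin{lemma}
\label{lemma:norm}
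Let $\Sigma$ be a finite set of primes containing those that divide $\df$, and suppose $\tilde\rho_\pi$ is exotic and unramified outside $\Sigma$. Let $x = x_\Sigma \otimes \bigotimes_{\pf \notin \Sigma} x_\pf$, where $x_\pf$ is fixed by $\SL_2(\Oc_\pf)$ and $x_\pf(1) = 1$. Then
$$\|f_x\|^2 \ll \|x_\Sigma\|^2 \prod_{\pf \in \Sigma} |\pf|^\eps.$$
\end{lemma}

\begin{proof}
Only $\chi = 1$ contributes to Eq.\ \eqref{eq:restriction}. The Rankin--Selberg formula \cite[Prop.\ 6]{Wa} then gives
$$
\|f_x\|^2 = \|\varphi_x\|^2 = C_F \frac{L^\Sigma(1, \Ad\,\pi)}{\zeta_F^\Sigma(2)} \|x_\Sigma\|^2 \prod_{\pf\in\Sigma}(1 - |\pf|^{-1}),
$$
where $C_F$ depends only on $F$. The function $L(s, \Ad\,\pi)$ is entire \cite{GJ}. It is the Artin $L$-function of a three-dimensional representation whose image has order at most $60$, so its conductor $Q$ is $O(\prod_{\pf \in \Sigma} |\pf|^3)$. The convexity bound gives $L(1, \Ad\,\pi) \ll Q^\eps$, and removing the Euler factors in $\Sigma$ costs at most $8^{\#\Sigma}$.
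\end{proof}

\subsection{Quadratic Extensions.}
\label{subsec:quadratic}
Let $K/F$ be a quadratic extension with conjugation $z \mapsto z'$, character $\chi$, relative different $\ef$ and discriminant $\Df = \Df_K$. Let $T$ be the torus $zz' = 1$. We write $T^\circ = \prod T^\circ_\pf$ for the maximal compact subgroup of $T(\Ab_f)$, and $\Oc_K^1 = T(F) \cap T^\circ$ for the units of relative norm one. Put
$$h_K^1 := \#\, T(F) \backslash T(\Ab_f)/T^\circ.$$
By Hilbert's Theorem 90, this is at most the class number of $K$.

Let $s$ be the character of $T(F_\infty)$ that is the sign at each real place of $F$ split in $K$, and is trivial at the other real places. For an ideal $\bfr \subset \Oc_K$, define
$$
\nu_K(\bfr) := \dim\{\phi: \Oc_K/\bfr \to \Cb \ :\ \phi(\varepsilon z) = s(\varepsilon)\phi(z) \text{ for all } \varepsilon \in \Oc_K^1\}.
$$
When $\Df \mid \nf$, we set
\begin{equation}
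\label{eq:MK}
M_K(\nf) := 2^{\omega(\Df) - 2} h_K^1 \sum_{\substack{\mf \mid \nf \\ (\mf, \Df) = 1}} \mu(\mf) \big(\chi(\mf) + \chi^*(\nf\df)\big)\, \nu_K(\nf\,\mf^{-1}\ef^{-1}).
\end{equation}
Here $\mu(\mf)$ is the M\"obius function, and $\chi^* := \chi$ if $\Df = (1)$, while $\chi^* := 0$ otherwise.

If $F = \Qb$ and $K$ has discriminant $D$, then $h_K^1 = 2^{1 - \omega(D)} h(D)$ is the order of the principal genus. In this case
\begin{equation}
\label{eq:MD}
M_K(N) = \frac{h(D)}{2} \sum_{m \mid N,\ (m, D) = 1} \mu(m) \chi_D(m)\, \nu_K\Big(\frac{N}{m\sqrt D}\Oc_K\Big).
\end{equation}
For $D = N = 12$ one finds $M_K(N) = 1$. This agrees with the example in \cite{Li}, where one of the two narrow classes gives $\eta^2$ and the other gives zero.

\section{Calculations}
\label{sec:calculations}

\subsection{Counting Theta Series.}
Let $\Xc_K$ be the set of characters $\theta$ of $T(F)\backslash T(\Ab)$ with $\theta_\infty = s$. They have finite order. For $\theta \in \Xc_K$, the Hecke character $z \mapsto \theta(z/z')$ of $K$ is trivial on $\Ab^\times$. It therefore defines a totally odd projective representation, with dihedral image of order $2\ord(\theta)$. By Tate's theorem, this is the projectivization of the representation induced from a Hecke character $\xi$ of finite order with $\xi|_{T(\Ab)} = \theta$. Let $\pi(\xi)$ be the corresponding automorphic representation.

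In this way, the pairs $(K, \{\theta, \theta^{-1}\})$ with $\theta^2 \neq 1$ correspond bijectively to the dihedral classes $[\pi]$ with projective image of order at least $6$. The remaining dihedral classes have projective image $(\Zb/2\Zb)^2$.

Since $\pi(\xi) \otimes \chi \cong \pi(\xi)$, multiplication by $\chi_\pf$ is a unitary involution $J_\pf$ of the Kirillov model of $\pi(\xi)_\pf$. It commutes with $\SL_2(F_\pf)$. We put $J := \bigotimes_\pf J_\pf$.

\begin{lemma}
\label{lemma:local}
Let $k \ge 0$, and let $W$ be the space of $U(\pf^k)$-fixed vectors in $\pi(\xi)_\pf$. If $k < \ord_\pf \Df$, then $W = 0$. Otherwise, let $m_j$ denote the multiplicity of $\theta|_{T_\pf^\circ}$ in the permutation representation on $\Oc_{K,\pf}/\pf^j\ef^{-1}$, with $m_{-1} := 0$. If $\pf \mid \Df$, then $\dim W = 2m_k$ and $\tr(J_\pf|W) = 0$. If $\pf \nmid \Df$, then
$$\dim W = m_k - \chi(\pf) m_{k-1}, \qquad \tr(J_\pf|W) = \chi(\pf)^{k + \ord_\pf\df}(m_k - m_{k-1}).$$
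\end{lemma}

\begin{proof}
Suppose first that $\pf$ splits, so that $J_\pf = 1$ and $T_\pf^\circ = \Oc_\pf^\times$. The case $k = 0$ is clear. For $k \ge 1$, the principal series model gives $\dim W = \#\mathbb P^1(\Oc/\pf^k)$ if $\theta$ is trivial on $1 + \pf^k$, and $W = 0$ otherwise. This is the multiplicity of $\theta$ in the permutation representation on the primitive vectors of $(\Oc/\pf^k)^2$, because $(\Oc/\pf^k)^\times$ acts freely on them. Hence it equals $m_k - m_{k-1}$.

Now suppose that $K_\pf$ is a field. By \cite[\S 1 and Theorem 4.6]{JL}, the restriction of $\pi(\xi)_\pf$ to $\SL_2(F_\pf)$ is a sum of two terms, indexed by $c \in F_\pf^\times$ modulo norms. The term for $c$ consists of the Kirillov functions supported on the class of $c$, so $J_\pf$ acts on it by $\chi_\pf(c)$. It is isomorphic to the $\theta^{-1}$-eigenspace of $T_\pf^\circ$ in the Weil representation on Schwartz functions on $K_\pf$. In this representation,
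$$\mathbf n(b)\phi(z) = \psi_\pf(bczz')\phi(z), \qquad \diag(a,a^{-1})\phi(z) = \chi_\pf(a)|a|_\pf\,\phi(az),$$
and the Weyl element acts by a multiple of the Fourier transform.

Let $\Lambda := \{z : czz' \in \pf^{-k}\df^{-1}\}$, and define $j$ by $c\Lambda\Lambda' = \pf^{-j}\df^{-1}\Oc_{K,\pf}$. The dual lattice is then $\Lambda^\vee = \pf^j\ef^{-1}\Lambda$. If $\pf$ ramifies, then $j = k$ for both values of $c$. If $\pf$ is inert, then $j = k$ when $\chi_\pf(c) = \chi(\pf)^{k + \ord_\pf \df}$, and $j = k-1$ for the other value of $c$.

A function $\phi$ is fixed by $\mathbf n(\pf^k)$ and $\bar{\mathbf n}(\pf^k)$ if and only if both $\phi$ and its Fourier transform are supported on $\Lambda$. These functions form the space $\Cb[\Lambda/\Lambda^\vee] \cong \Cb[\Oc_{K,\pf}/\pf^j\ef^{-1}]$ if $\Lambda^\vee \subset \Lambda$, and the zero space otherwise.

For $k = 0$, the two unipotent groups generate $U(\pf^k)$. For $k \ge 1$, we need in addition the elements $\diag(a, a^{-1})$ with $a \in 1+\pf^k$. Since $\pf^k\Lambda \subset \Lambda^\vee$, they act on this space by the scalar $\chi_\pf(a)$. This character of $1 + \pf^k$ is trivial exactly when $k \ge \ord_\pf\Df$. Permutation representations are self-dual, so adding the two terms proves the lemma.
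\end{proof}

\begin{prop}
\label{prop:theta}
We have $M_K(\nf) \ge 0$ and
$$\dim\Theta(\nf) = \sum_{K:\ \Df_K \mid \nf} M_K(\nf) + O(|\nf|^{1+\eps}).$$
\end{prop}

\begin{proof}
For $\theta \in \Xc_K$, let $t(\theta) \ge 0$ be the trace of $1 + J$ on $\pi(\xi)_f^{U(\nf)}$. Suppose $\theta^2 \neq 1$. Then $\chi$ is the only nontrivial self-twist of $\pi(\xi)$. The archimedean Whittaker function is supported on totally positive determinants, so $\varphi_x\cdot(\chi\circ\det) = \varphi_{Jx}$. Eq.\ \eqref{eq:restriction} now reads $\|f_x\|^2 = \langle\varphi_x, \varphi_{x + Jx}\rangle$. Hence the kernel of $x \mapsto f_x$ is the $(-1)$-eigenspace of $J$, and $\dim S(\pi(\xi), \nf) = t(\theta)/2$.

By Lemma \ref{lemma:local}, $t(\theta) = 0$ unless $\Df \mid \nf$. In that case, multiplying the local formulas gives
$$
t(\theta) = 2^{\omega(\Df)} \sum_{\mf \mid \nf,\ (\mf,\Df) = 1} \mu(\mf)\big(\chi(\mf) + \chi^*(\nf\df)\big)\, m(\theta, \nf\,\mf^{-1}\ef^{-1}),
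$$
where $m(\theta, \bfr)$ is the multiplicity of $\theta|_{T^\circ}$ in $\Cb[\Oc_K/\bfr]$. A character of $T^\circ$ is the restriction of exactly $h_K^1$ elements of $\Xc_K$ if it agrees with $s$ on $\Oc_K^1$, and of none otherwise. So $\sum_\theta m(\theta, \bfr) = h_K^1\nu_K(\bfr)$, and
$$M_K(\nf) = \frac14\sum_{\theta\in\Xc_K} t(\theta) \ge 0.$$

As $\theta$ and $\theta^{-1}$ give the same class, the terms with $\theta^2 \ne 1$ add up to the dimension of the corresponding part of $\Theta(\nf)$. It remains to bound the terms with $\theta^2 = 1$, and the part of $\Theta(\nf)$ with projective image $(\Zb/2\Zb)^2$. Both are indexed, with bounded multiplicity, by quadratic and biquadratic extensions of $F$ that are unramified at the primes not dividing $\nf$. There are $O(4^{\omega(\nf)})$ of these, and each contributes $O(|\nf|^{1+\eps})$ by Lemma \ref{lemma:fixed}.
\end{proof}

\subsection{Vector-Valued Forms.}
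\label{subsec:vector}
Fix a finite set $S$ of primes of $F$ that contains those dividing $30\df$ and meets every narrow ideal class. Let $\rf$ be a squarefree ideal prime to $S$, and put
$$R := |\rf|, \qquad \Sigma := S \cup \{\pf \mid \rf\}.$$
Consider the exotic classes $[\pi]$ for which $\tilde\rho_\pi$ is unramified outside $\Sigma$ and ramified at every $\pf \mid \rf$. We sort them into \emph{families} according to the conjugacy classes of the restrictions of $\tilde\rho_\pi$ to the decomposition groups at the primes in $\Sigma$.

For $\pf \in S$ there are finitely many possible restrictions, since $F_\pf$ has finitely many extensions of degree at most $60$. For $\pf \mid \rf$ the restriction is tame. The tame Galois group has two topological generators, and the image lies in $S_4$ or $A_5$, so there are at most $24^2 + 60^2$ possibilities. Therefore
\begin{equation}
\label{eq:families}
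\text{there are } O(R^\eps) \text{ families for each } \rf.
\end{equation}

Fix a family $\Fc$, and a representative $\pi$ of each class in it. For each $\pf \in \Sigma$, choose a lift with finite image of the common local projective representation, and let $\pi'_\pf$ be the corresponding representation of $\GL_2(F_\pf)$. For $\pf \in S$, we take it from a finite list that depends only on $F$. For $\pf \mid \rf$, we take it to be tame. This is possible because any lift is scalar on wild inertia. If $p$ is the residue characteristic, which is odd, twisting by the inverse of the square root of $p$-power order of the $p$-primary part of the determinant makes the lift tame.

For each $\pi \in \Fc$ and each prime $\pf$, we can now write
$$\pi_\pf = \pi'_\pf \otimes \mu_\pf$$
with $\mu_\pf$ unitary. For $\pf \in \Sigma$, the representation $\pi'_\pf$ is independent of $\pi$. For $\pf \notin \Sigma$, we take $\pi'_\pf$ unramified with trivial central character. Its spherical vector $x_\pf^\circ$ has the value $|\pf|^{-j/2}\lambda_\pi(\pf^j)$ on elements of valuation $j \ge 0$. If $\tilde\rho_\pi(\mathrm{Frob}_\pf)$ is viewed as a rotation through the angle $\vartheta$, then
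\begin{equation}
\label{eq:lambda}
\lambda_\pi(\pf^{2k}) = \sum_{|j| \le k} e^{ij\vartheta}.
\end{equation}
We extend $\lambda_\pi$ multiplicatively to the ideals prime to $\Sigma$.

Next we choose a finite-dimensional $\GL_2(\Oc_\pf)$-stable subspace $V_\pf \subset \pi'_\pf$ for each $\pf \in \Sigma$.
\begin{itemize}
\item For $\pf \in S$, it is generated by the characteristic function of $\{y : 0 \le \ord_\pf y \le 1\}$. Its dimension is $O(1)$.
\item For $\pf \mid \rf$, it is the space of vectors fixed by $1 + \pf M_2(\Oc_\pf)$. Inertia acts in the chosen lift by two distinct tame characters. So $\pi'_\pf$ is either a principal series induced from two tame characters that differ on $\Oc_\pf^\times$, or a supercuspidal representation of depth zero. Accordingly, $V_\pf$ is an irreducible representation of $\GL_2(\Oc/\pf)$ of dimension $|\pf| + 1$ or $|\pf| - 1$.
\end{itemize}
Put $V := \bigotimes_{\pf\in\Sigma}V_\pf$, and let $\sigma = \bigotimes \sigma_\pf$ be the unitary representation on the dual space $V^*$. We regard it as a representation of $\Gamma := \SL_2(\Oc)$. For $\pi \in \Fc$, define $G_\pi: \Hc^g \to V^*$ by
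$$
G_\pi(\tau)(x) := \Nm(v)^{1/2} f_{\iota(x)}(\tau), \qquad \iota(x) := \Big(x\prod_{\pf\in\Sigma}\mu_\pf\Big) \otimes \bigotimes_{\pf\notin\Sigma}\mu_\pf x_\pf^\circ \in \pi_f.
$$
For $\gamma = \smat abcd \in \Gamma$, it satisfies
\begin{equation}
\label{eq:automorphy}
G_\pi(\gamma\tau) = j(\gamma,\tau)\sigma(\gamma)G_\pi(\tau), \qquad j(\gamma,\tau) := \frac{\Nm(c\tau+d)}{|\Nm(c\tau+d)|}.
\end{equation}

By the choice of $S$, there are $\pf_0 \in S$ and $n_0 \gg 0$ with $(n_0) = \pf_0\rf^{-1}$. In particular $\Nm(n_0) \asymp 1/R$. Call $\alpha \in \Oc$ \emph{admissible} if it is totally positive and prime to $\Sigma$.

\begin{lemma}
\label{lemma:G}
The functions $G_\pi$ for $\pi \in \Fc$ are pairwise orthogonal, and $\|G_\pi\|^2 \ll R^{1+\eps}$. For admissible $\alpha$, the Fourier coefficient of $\Nm(v)^{-1/2}G_\pi$ at $n = n_0\alpha^2$ is
$$\beta_\pi\, \lambda_\pi(\alpha^2)\, e_\alpha.$$
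Here $|\beta_\pi| \gg R^{-\eps}$ and $\beta_\pi$ is independent of $\alpha$. The vector $e_\alpha = \bigotimes e_{\alpha,\pf} \in V^*$ is a tensor product of unit vectors and is independent of $\pi$. It satisfies
\begin{equation}
\label{eq:eigen}
\sigma_\pf(\mathbf n(b))e_{\alpha,\pf} = \psi_\pf(-bn)e_{\alpha,\pf} \qquad (b \in \Oc_\pf).
\end{equation}
\end{lemma}

\begin{proof}
Orthogonality follows from Eq.\ \eqref{eq:restriction}. Summing the bound of Lemma \ref{lemma:norm} over an orthonormal basis of $V$ gives $\|G_\pi\|^2 \ll R^\eps\dim V \ll R^{1+\eps}$.

Let $\ev_n \in V^*$ be evaluation at $n$, and put $\mu_f := \prod_\pf\mu_\pf$. By Eq.\ \eqref{eq:fx}, the coefficient in question is
$$\Nm(n_0)^{1/2}\mu_f(n_0)\,\mu_f(\alpha)^2\,\lambda_\pi(\alpha^2)\,\ev_n.$$
The central character of $\pi_f$ is trivial on $\alpha$, because $\alpha \gg 0$. So $\mu_f(\alpha)^{-2}$ is the value at $\alpha$ of the central character of $\bigotimes_{\pf \in \Sigma}\pi'_\pf$, which is independent of $\pi$. Moreover $\ev_n = \ev_{n_0}\circ\diag(\alpha^2,1)$ has the same norm as $\ev_{n_0}$. We may therefore take
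$$e_\alpha := \mu_f(\alpha)^2\,\ev_n/\|\ev_{n_0}\|, \qquad \beta_\pi := \Nm(n_0)^{1/2}\mu_f(n_0)\|\ev_{n_0}\|,$$
and Eq.\ \eqref{eq:eigen} is immediate.

It remains to bound $\|\ev_{n_0}\|$ from below. On $V_\pf$ with $\pf \in S$, its square is at least $1/2$. For $\pf \mid \rf$, the character $b \mapsto \psi_\pf(bn_0)$ of $\Oc/\pf$ is nontrivial, so it occurs in $V_\pf$. An eigenvector is supported on $n_0 + \Oc_\pf = n_0(1+\pf)$ and is invariant under $1+\pf$. It is thus a multiple of the characteristic function of this set, which has volume $1/(|\pf|-1)$. Hence $|\beta_\pi|^2 \gg R^{-1}\prod_{\pf\mid\rf}(|\pf|-1) \gg R^{-\eps}$.
\end{proof}

\subsection{Kloosterman Sums.}
Let $\alpha_1, \alpha_2$ be admissible, and put $m := n_0\alpha_1^2$ and $n := n_0\alpha_2^2$. For $0 \ne c \in \Oc$, define
\begin{equation}
\label{eq:Kl}
\mathrm{Kl}(c) := \sum_{d \in (\Oc/c)^\times} \langle\sigma(\gamma)^{-1}e_{\alpha_1}, e_{\alpha_2}\rangle\, \ebf\Big(\frac{ma+nd}{c}\Big),
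\end{equation}
where $\gamma = \smat abcd$ is any element of $\Gamma$ with lower row $(c, d)$. The next lemma saves a square root at each prime of $\rf$ that does not divide $c$. At the other primes of $\Sigma$, the trivial bound will be enough.

\begin{lemma}
\label{lemma:Kl}
Write $(c) = \cf_0\cf_1$, where $\cf_0$ is supported on $\Sigma$ and $\cf_1$ is prime to $\Sigma$. Then
$$\mathrm{Kl}(c) \ll R^{-1/2+\eps}\,|\cf_0|^{3/2}\,|(\alpha_1^2,\cf_1)|^{1/2}\,|\cf_1|^{1/2+\eps}.$$
\end{lemma}

\begin{proof}
For $\gamma \in \SL_2(\Oc_\pf)$ with lower left entry $c$, put
$$k_\pf(\gamma) := \langle\sigma_\pf(\gamma)^{-1}e_{\alpha_1,\pf}, e_{\alpha_2,\pf}\rangle\,\psi_\pf\Big(-\frac{ma+nd}{c}\Big),$$
omitting the first factor if $\pf \notin \Sigma$. By Eq.\ \eqref{eq:eigen}, this function is invariant under $\mathbf n(\Oc_\pf)$ on both sides. So it depends only on $d \bmod c\,\Oc_\pf$. The summand in Eq.\ \eqref{eq:Kl} is $\prod_\pf k_\pf(\gamma)$. The Chinese remainder theorem gives $\mathrm{Kl}(c) = \prod_\pf \mathrm{Kl}_\pf$, where $\mathrm{Kl}_\pf$ is the sum of $k_\pf$ over $d \in (\Oc_\pf/c)^\times$.

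For $\pf \notin \Sigma$, this is a classical Kloosterman sum. By the Weil bound (see \cite{BM} for number fields), the product of these factors is $O(|(\alpha_1^2,\cf_1)|^{1/2}|\cf_1|^{1/2+\eps})$. The factors with $\pf \in S$ or $\pf \mid \cf_0$ contribute at most $|\cf_0|$. It now suffices to show that
\begin{equation}
\label{eq:Bessel}
|\mathrm{Kl}_\pf| \le 2q^{-1/2} \qquad \text{for } \pf\mid\rf,\ \pf\nmid c,\ q := |\pf|,
\end{equation}
because the product of these bounds is at most $2^{\omega(\rf)}R^{-1/2}|\cf_0|^{1/2}$.

In this case $\mathrm{Kl}_\pf$ has a single term. The vector $e := e_{\alpha_2,\pf}$ spans the eigenspace in $\sigma_\pf$ of a nontrivial character $\psi_0$ of $\mathbf n(\Fb_q)$. Up to a scalar of modulus one, $e_{\alpha_1,\pf}$ is a translate of $e$ by a diagonal matrix. So $|\mathrm{Kl}_\pf| = |\langle\sigma_\pf(\gamma_0)e,e\rangle|$ for some $\gamma_0 \in \GL_2(\Fb_q)$ with nonzero lower left entry, and
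$$\langle\sigma_\pf(\gamma_0)e,e\rangle = \frac1q\sum_{b\in\Fb_q}\overline{\psi_0(b)}\,\tr\sigma_\pf(\gamma_0\mathbf n(b)).$$
The matrices $\gamma_0\mathbf n(b)$ are not scalar. They have the same determinant $\delta$, and their traces run over $\Fb_q$.

The representation $\sigma_\pf$ is attached to a character $\kappa$ of $E^\times$, where $E = \Fb_q\times\Fb_q$ in the principal series case and $E = \Fb_{q^2}$ in the cuspidal case. By the character table of $\GL_2(\Fb_q)$, its character at a nonscalar matrix of trace $t$ and determinant $\delta$ is $\pm\sum\kappa(z)$. Here $z$ runs over the elements of $E$ of trace $t$ and norm $\delta$, and the sign depends only on $E$. Therefore
$$|\mathrm{Kl}_\pf| = \frac1q\Big|\sum_{z\in E,\ \Nm_{E/\Fb_q} z = \delta}\kappa(z)\psi_1(\tr_{E/\Fb_q} z)\Big|$$
for a nontrivial character $\psi_1$ of $\Fb_q$. This is a twisted Kloosterman sum for the \'etale algebra $E$, which is at most $2\sqrt q$ in absolute value \cite[\S 7]{Deligne}. This proves Eq.\ \eqref{eq:Bessel}.
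\end{proof}

\subsection{Poincar\'e Series.}
We can now bound the Hecke eigenvalues of a family in mean square.

\begin{prop}
\label{prop:mean}
Let $\alpha$ run over admissible elements of norm at most $X$ that generate distinct ideals. For any complex numbers $y_\alpha$, we have
$$
\sum_{\pi\in\Fc}\Big|\sum_\alpha y_\alpha\lambda_\pi(\alpha^2)\Big|^2 \ll (RX)^\eps\Big(R\sum_\alpha|y_\alpha|^2 + X\Big(\sum_\alpha|y_\alpha|\Big)^2\Big).
$$
\end{prop}

\begin{proof}
Fix a nonzero smooth function $h \ge 0$ with compact support in $(1,2)$, and put $H(v) := \prod_{i=1}^g h(v_i)$. With $n = n_0\alpha^2$ and $\Gamma_\infty := \mathbf n(\Oc)$, define
\begin{align*}
\phi_\alpha(\tau) &:= \Nm(n)^{-1/2}H(nv)\ebf(nu)e_\alpha, \\
P_\alpha(\tau) &:= \sum_{\gamma\in\Gamma_\infty\backslash\Gamma} j(\gamma,\tau)^{-1}\sigma(\gamma)^{-1}\phi_\alpha(\gamma\tau).
\end{align*}
By Eq.\ \eqref{eq:eigen}, the series is well defined. It satisfies Eq.\ \eqref{eq:automorphy} and has compact support modulo $\Gamma$. Unfolding and applying Lemma \ref{lemma:G}, we find
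\begin{equation}
\label{eq:unfold}
\langle G_\pi,P_\alpha\rangle = C\beta_\pi\lambda_\pi(\alpha^2),
\end{equation}
where $C > 0$ depends only on $F$ and $h$. We claim that
\begin{equation}
\label{eq:PP}
\langle P_{\alpha_1},P_{\alpha_2}\rangle \ll \mathbf 1_{\alpha_1 = \alpha_2} + (RX)^\eps X/R.
\end{equation}

Let $m = n_0\alpha_1^2$ and $n = n_0\alpha_2^2$. We unfold $P_{\alpha_2}$ and sort the terms of $P_{\alpha_1}$ by the entry $c$ of $\gamma$. The terms with $c = 0$ come from $\gamma = \diag(\varepsilon,\varepsilon^{-1})$ with $\varepsilon \in \Oc^\times$. The integral over $u$ vanishes unless $\varepsilon^2m = n$, which forces $\alpha_1 = \alpha_2$ and $\varepsilon = \pm1$. These terms contribute $O(1)$.

For $c \ne 0$, we write $\gamma\tau = a/c - c^{-2}(\tau + d/c)^{-1}$, sum over the right translates of $\gamma$ by $\Gamma_\infty$, and shift $\tau$ by $-d/c$. The contribution of $c$ becomes $\mathrm{Kl}(c)I(c)$, where
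$$
I(c) \ll \prod_{i=1}^g \frac{1}{\sqrt{m_in_i}}\int_{\Hc} h\Big(\frac{m_iv}{c_i^2(u^2+v^2)}\Big)h(n_iv)\frac{du\,dv}{v^2}.
$$
On the support of the $i$-th integrand we have $1 < n_iv < 2$ and $c_i^2(u^2+v^2) < m_iv$. It follows that $c_i^2 < m_in_i$ and $|u| < \sqrt{2m_i/n_i}/|c_i|$. Hence $I(c) \ll |\Nm(c)|^{-1}$, and $I(c) = 0$ unless $c$ lies in the box $|c_i| < \sqrt{m_in_i}$.

In this box, $|\Nm(c)| < Y := \Nm(mn)^{1/2} \ll X^2/R$. By Dirichlet's unit theorem, a principal ideal has $O(\log^{g-1}(2+Y))$ generators in the box. Lemma \ref{lemma:Kl} now bounds the sum over $c \ne 0$ by a constant multiple of
$$
(RX)^\eps R^{-1/2}\sum_{|\cf_0| \le Y}|\cf_0|^{1/2}\sum_{|\cf_1|\le Y/|\cf_0|}\frac{|(\alpha_1^2,\cf_1)|^{1/2}}{|\cf_1|^{1/2}} \ll (RX)^{\eps}\Big(\frac YR\Big)^{1/2}\sum_{|\cf_0|\le Y}1.
$$
The number of ideals $\cf_0$ supported on $\Sigma$ with norm at most $Y$ is at most $Y^\eps\prod_{\pf\in\Sigma}(1-|\pf|^{-\eps})^{-1} \ll (RY)^\eps$. This proves Eq.\ \eqref{eq:PP}.

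Finally, put $P := \sum_\alpha\overline{y_\alpha}P_\alpha$. Bessel's inequality states that
$$\sum_{\pi\in\Fc}\frac{|\langle G_\pi,P\rangle|^2}{\|G_\pi\|^2} \le \|P\|^2.$$
The proposition follows from Eqs.\ \eqref{eq:unfold} and \eqref{eq:PP} together with Lemma \ref{lemma:G}.
\end{proof}

\section{Proof.}
\label{sec:proof}
We first bound the number of exotic forms, and then compare it with the number of theta series.

\begin{proof}[Proof of Theorem \ref{thm:exotic}]
By \S \ref{subsec:weight1}, we have to count exotic classes $[\pi]$. Each of them belongs to a family for some squarefree $\rf \mid \nf$ prime to $S$. In view of \eqref{eq:families}, it suffices to show that every family $\Fc$ has $O(R^{6/7+\eps})$ members.

Let $\pf \notin \Sigma$. The order of $\tilde\rho_\pi(\mathrm{Frob}_\pf)$ lies in $\{1,2,3,5\}$ if the image is $A_5$, and in $\{1,2,3,4\}$ if it is $A_4$ or $S_4$. From Eq.\ \eqref{eq:lambda} one checks Duke's relations \cite[Prop.\ 2]{Duke}
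\begin{align*}
\lambda_\pi(\pf^{12}) - \lambda_\pi(\pf^8) - \lambda_\pi(\pf^2) &= 1 \qquad \text{for } A_5, \\
\lambda_\pi(\pf^8) - \lambda_\pi(\pf^4) - \lambda_\pi(\pf^2) &= 1 \qquad \text{for } A_4 \text{ and } S_4.
\end{align*}

Let $L := \max(R^{1/7}, L_0)$, where $L_0$ is large in terms of $F$. Let $\mathcal L$ be a set of totally positive generators, one for each narrowly principal prime outside $\Sigma$ with norm in $(L,2L]$. At most $7$ primes dividing $\rf$ have norm greater than $L$. So the prime ideal theorem gives $\#\mathcal L \gg L/\log L$.

For $\ell \in \mathcal L$, put $y_{\ell^6} = 1$ and $y_{\ell^4} = y_\ell = -1$, and let all other $y_\alpha$ vanish. Then $\sum y_\alpha\lambda_\pi(\alpha^2) = \#\mathcal L$ for every $\pi \in \Fc$ with image $A_5$. By Prop.\ \ref{prop:mean} with $X = (2L)^6$, the number of these $\pi$ is
$$\ll R^\eps\big(R/\#\mathcal L + L^6\big) \ll R^{6/7+\eps}.$$
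The choice $y_{\ell^4} = 1$, $y_{\ell^2} = y_\ell = -1$ gives the same bound for $A_4$ and $S_4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Hilbert}]
By Lemma \ref{lemma:fixed}, an exotic class contributes $O(|\nf|^{1+\eps})$ to the dimension in Eq.\ \eqref{eq:decomp}. It contributes nothing unless $\tilde\rho_\pi$ is unramified outside $\nf$. Theorem \ref{thm:exotic} therefore gives
\begin{equation}
\label{eq:difference}
\dim S_1(\nf) - \dim\Theta(\nf) \ll |\nf|^{1+\eps}|\rad\nf|^{6/7}.
\end{equation}
Together with Prop.\ \ref{prop:theta}, this is the formula in Eq.\ \eqref{eq:Hilbert}. There are $O(2^{\omega(\nf)})$ fields $K$ in the sum. For each of them, $h_K^1 \ll |\Df_K|^{1/2+\eps}$ and $\nu_K(\nf\,\mf^{-1}\ef^{-1}) \le |\nf|^2/(|\mf|^2|\Df_K|)$. This gives the upper bound.

If $K$ is a CM field, then $s = 1$ and $\Oc_K^1$ is the group of the $w_K$ roots of unity in $K$. A nontrivial root of unity has at most $4^g$ fixed points on $\Oc_K/\bfr$. So $\nu_K(\bfr) = |\bfr|/w_K + O(1)$ by Burnside's lemma. When $\Df = \Df_K \ne (1)$, we obtain
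\begin{equation}
\label{eq:CM}
M_K(\nf) = \frac{2^{\omega(\Df)-2}h_K^1}{w_K|\Df|}\,|\nf|^2\prod_{\pf\mid\nf}\Big(1-\frac{\chi(\pf)}{|\pf|^2}\Big) + O(|\nf|^{1/2+\eps}).
\end{equation}
The product is at least $1/\zeta_F(2)$, and the other terms in Prop.\ \ref{prop:theta} are nonnegative. Hence $\dim\Theta(\nf) \gg_K |\nf|^2$ for large $|\nf|$, and the last assertion follows from Eq.\ \eqref{eq:difference}.
\end{proof}

For Theorem \ref{thm:main}, it remains to see that the real quadratic fields contribute less than the imaginary ones. From now on $F = \Qb$ and $N \ge 16$.

\begin{prop}
\label{prop:real}
Let $B(N) := \sum L(1,\chi_D)/\sqrt D$, where the sum is over the fundamental discriminants $D > 1$ dividing $N$. Then
$$\dim\Theta(N) = A(N)N^2 + O\Big(\frac{B(N)N^2}{\log N} + N^{1+\eps}\Big).$$
\end{prop}

\begin{proof}
We apply Prop.\ \ref{prop:theta}. By Eq.\ \eqref{eq:CM}, the imaginary fields contribute $A(N)N^2 + O(N^{1/2+\eps})$.

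Let $K$ be real with discriminant $D \mid N$, and let $\varepsilon > 1$ generate its totally positive units. For an ideal $\bfr \mid N\Oc_K$, the number $\nu_K(\bfr)$ is at most the number of orbits of $\varepsilon$ on $\Oc_K/\bfr$. There are $O(N^{1/2+\eps})$ residue classes whose annihilator $\af$ has norm at most $\sqrt N$. If any other class has an orbit of length $k$, then $\af \mid \varepsilon^k - 1$, and so
$$\sqrt N < |\af| \le \varepsilon^k + \varepsilon^{-k} - 2 < \varepsilon^k.$$
Hence $\nu_K(\bfr) \le 2|\bfr|\log\varepsilon/\log N + O(N^{1/2+\eps})$. We insert this into Eq.\ \eqref{eq:MD} and use the class number formula $h(D)\log\varepsilon = \sqrt D\,L(1,\chi_D)$. The result is
$$M_K(N) \ll \frac{L(1,\chi_D)}{\sqrt D}\frac{N^2}{\log N} + N^{1+\eps},$$
and summing over $D$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Eq.\ \eqref{eq:main1} is a special case of Eq.\ \eqref{eq:difference}. To prove Eq.\ \eqref{eq:main2}, we compare $B(N)$ with $A(N)$. By the class number formula and the bound $h(-\Delta) \ge 1$, we have
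\begin{equation}
\label{eq:Alower}
A(N) \asymp \sum_{D<0,\ D\mid N}\frac{L(1,\chi_D)}{\sqrt{|D|}}, \qquad A(N) \gg \frac1\Delta.
\end{equation}

By \cite[Prop.\ 2.2]{GS} and Mertens' theorem, all but $O(Q^{1/4})$ fundamental discriminants with $|D| \le Q$ satisfy
$$(\log\log Q)^{-1} \ll L(1,\chi_D) \ll \log\log Q.$$
We apply this in dyadic ranges. The exceptional discriminants are so sparse that the sum of $|D|^{-1/2}\log|D|$ over all of them converges.

Let $Z^\pm$ be the sum of $|D|^{-1/2}$ over the fundamental discriminants $D \mid N$ with $\pm D > 0$, where $D = 1$ is included in $Z^+$. Using $L(1,\chi_D) \ll \log|D|$ for the exceptional $D$, and then Eq.\ \eqref{eq:Alower}, we get
\begin{align*}
B(N) &\ll Z^+\log\log N, \\
Z^- &\ll A(N)\log\log N + 1 \ll \Delta\, A(N)\log\log N.
\end{align*}
Multiplication by $\chi_{-\Delta}$ is a bijection from the even to the odd real characters modulo $N$, and it increases conductors by a factor of at most $\Delta$. So $Z^+ \le \sqrt\Delta\,Z^-$, and therefore
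$$B(N) \ll \Delta^{3/2}(\log\log N)^2A(N).$$
Now Eq.\ \eqref{eq:main2} follows from Prop.\ \ref{prop:real} and Eq.\ \eqref{eq:main1}. The error $O(N^{13/7+\eps})$ is absorbed because $A(N) \gg 1/\Delta$.

Finally, the error term in Eq.\ \eqref{eq:main2} tends to zero on the set of those $N$ that are divisible by some $-\Delta$ with $\Delta \le \max(4,\sqrt{\log N})$. This set contains the multiples of $3$ and of $4$. It has density one because the sum of $1/p$ over the primes $p \equiv 3 \bmod 4$ diverges.
\end{proof}

\end{document}
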